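\documentclass{amsart}

\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\br}{\overline}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\CNED}{\mathit{CNED}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\loc}{loc}

\begin{document}
\title[Minimal non-removable sets]{Minimal non-removable sets for quasiconformal maps in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a continuum in $\R^4$, and in $\R^n$ for every $n\geq 4$, that is not removable for quasiconformal homeomorphisms although each of its proper compact subsets is removable. Hence, in these dimensions the union of two compact removable sets need not be removable, removability is not a local property, and a non-removable set need not contain a totally disconnected non-removable set. This answers questions of Jones--Smirnov and Bishop in the negative, in contrast to the recent positive answers in the plane. Our main theorem is a unique continuation principle: a homeomorphism that is quasiconformal off the continuum and near one of its points is quasiconformal everywhere. The proof rests on a distortion estimate that is derived from triple linking numbers.
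\end{abstract}

\maketitle

\section{Introduction}

\subsection{Unions of removable sets}
Let $\Omega\subset\R^n$, $n\geq 2$, be open. All embeddings and diffeomorphisms between $n$-dimensional sets will be orientation-preserving. A topological embedding $f\colon\Omega\to\R^n$ is \textit{$K$-quasiconformal} if $f\in W^{1,n}_{\loc}(\Omega)$ and $\|Df\|^n\leq KJ_f$ almost everywhere. A compact set $A\subset\R^n$ is \textit{removable} if each homeomorphism of $\R^n$ that is quasiconformal in $\R^n\setminus A$ is quasiconformal in $\R^n$.

Sets of $\sigma$-finite Hausdorff $(n-1)$-measure are removable \cite{Geh62}, and so are boundaries of John and H\"older domains \cite{JS00}. Ntalampekos \cite{Nta24a,Nta24b} placed these examples in one class of removable sets, the sets that are countably negligible for extremal distances ($\CNED$), and asked whether this class contains all removable sets. Behind that problem lie three older questions.
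\begin{enumerate}[(Q1)]
\item Is the union of two compact removable sets removable? See \cite[p.~264]{JS00}.
\item Is removability local? That is, if $A$ is removable and $\Omega$ is any open set, is every embedding of $\Omega$ that is quasiconformal in $\Omega\setminus A$ quasiconformal in $\Omega$? See \cite[Question 4]{Bis94} and \cite[Question 2]{Nta19}.
\item Does every compact non-removable set contain a totally disconnected compact non-removable set? This is also due to Bishop; see the discussion of \cite[Theorem 1.6]{Nta26}.
\end{enumerate}
The first two are stated as open problems in $\R^n$ in \cite[Section 1.2]{Nta24b}. In the plane, (Q1) was known for some special classes of sets \cite{You16}. Very recently Ntalampekos \cite[Theorems 1.5--1.8]{Nta26}, relying on a result announced in \cite{Ope26}, showed that planar removable sets are exactly the compact $\CNED$ sets, and deduced that all three questions have an affirmative answer for $n=2$. We show that all three have a negative answer from dimension four onwards.

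\begin{theorem}\label{theorem:minimal}
Let $n\geq4$. There exists a non-removable continuum $E\subset\R^n$ such that every compact proper subset of $E$ is removable. In particular:
\begin{enumerate}[\upshape(i)]
\item There exist two compact removable sets whose union is not removable.
\item There exist a compact removable set $A$, a ball $\Omega$, and an embedding of $\Omega$ that is quasiconformal in $\Omega\setminus A$ but not in $\Omega$.
\item There exists a compact non-removable set all of whose totally disconnected compact subsets are removable.
\end{enumerate}
\end{theorem}

Each point of $E$ has a compact neighborhood in $E$ that is removable. Therefore no condition of a local nature characterizes removability when $n\geq 4$. For instance, a union of two compact $\CNED$ sets is $\CNED$ \cite[Theorem 1.2]{Nta24b}, so one of the two sets in (i) is not $\CNED$. The theorem also has a consequence for the metric definition of quasiconformality. By \cite[Theorem 1.2]{Nta24a}, a homeomorphism whose eccentric distortion is bounded outside a compact set is quasiconformal outside that set. Thus, the two sets in (i) are exceptional for the eccentric and for the metric definition, while their union is exceptional for neither.

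In fact, finite unions of removable sets obey no law other than monotonicity.

\begin{corollary}\label{corollary:patterns}
Let $n\geq 4$ and let $\Delta$ be a non-empty family of subsets of $\{1,\dots,m\}$ that is closed under taking subsets. There exist compact sets $A_1,\dots,A_m\subset\R^n$ such that $\bigcup_{i\in I}A_i$ is removable if and only if $I\in\Delta$.
\end{corollary}

\subsection{Unique continuation of quasiconformality}
Both results follow from our main theorem. Here $m_n$ is the Lebesgue measure in $\R^n$.

\begin{theorem}\label{theorem:main}
Let $n\geq4$. There exists a continuum $E\subset \R^n$ with $m_n(E)=0$ that has the following properties.
\begin{enumerate}[\upshape(i)]
\item \textup{(Non-removability)} There exists a homeomorphism of $\R^n$ that is smooth and quasiconformal in $\R^n\setminus E$, but is not quasiconformal in $\R^n$.
\item \textup{(Unique continuation)} Let $\Omega\supset E$ be open and let $f\colon\Omega\to\R^n$ be a topological embedding that is $K$-quasiconformal in $\Omega\setminus E$. If $f$ is quasiconformal in a neighborhood of one point of $E$, then $f$ is $K$-quasiconformal in $\Omega$.
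\end{enumerate}
\end{theorem}

Non-removable sets in higher dimensions were constructed in \cite{KW96,Bis98,NW20}. As in the work of Ntalampekos--Wu \cite{NW20}, our exceptional homeomorphism shrinks pieces of $\R^n\setminus E$ by similarities. The new difficulty is to ensure that such a deformation cannot be cut off. For this we place in $\R^n\setminus E$ a device that we call a \textit{hinge}. It has two leaves, each carrying a row of beads, and a pin that passes alternately through beads of the two rows. The beads and the pin extend along a thin cable to a distant part of $E$. If a map is quasiconformal on the hinge and at the far end of the cable, then it keeps the two leaves close together, no matter how long the cable is. This is the hinge lemma of Section \ref{section:hinge}. On the other hand, a map that is allowed to have large distortion at the far end can withdraw the pin while moving every point very little. In Section \ref{section:proof} we install hinges at infinitely many scales.

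The length of the cable is harmless because each bead carries a cycle of codimension two whose coefficients decay exponentially along the cable. This decay comes from the map that defines Smale's solenoid \cite{Sma67}. The coefficients of a one-dimensional cycle cannot decay in this way, and in $\R^4$ one of two linked cycles of positive dimension is necessarily one-dimensional. For this reason we do not work with linking numbers alone. We use Milnor's triple linking numbers \cite{Mil54}, expressed through Chen's iterated integrals \cite{Che77}, together with a rank argument. The idea of bounding conformal quantities by linking invariants appears in the work of Freedman--He \cite{FH91}.

Our method says nothing about $n=3$, where cycles of codimension two are curves. In that dimension (Q1)--(Q3) remain open.

\section{The hinge lemma}\label{section:hinge}

From now on $n\geq4$. We write $a\lesssim b$ if $a\leq Cb$, where $C$ depends only on $n$ and, when a $K$-quasiconformal map is under discussion, on $K$. The \textit{distortion} of a smooth embedding $F$ is the function $K_F=\|DF\|^n/J_F$. Points of $\R^n$ are written as $(x,s)$ or $(x,t)$ with $x\in\R^{n-1}$, and $e_1,e_2$ are the first two basis vectors.

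\subsection{Known results}
By \cite[Theorem 18.1]{Vai71}, there exists $\lambda=\lambda(n,K)\in (0,1)$ such that a $K$-quasiconformal embedding $G$ of $B(z,r)$ maps $B(z,\lambda r)$ into the largest ball centered at $G(z)$ and contained in $G(B(z,r))$. This gives the next lemma.

\begin{lemma}\label{lemma:local}
If $G$ is $K$-quasiconformal in $B(z,r)$, then the convex hull of $G(B(z,\lambda r))$ lies in $G(B(z,r))$ and has diameter $\lesssim m_n(G(B(z,r)))^{1/n}$.
\end{lemma}

Suppose that $G$ is $K$-quasiconformal in an open set $V$ that contains the $r$-neighborhood of a path or of a chain of affine simplices. Subdivide into pieces of diameter less than $\lambda r$, and replace the image of each piece by the affine simplex spanned by the images of its vertices. We call the result the \textit{straightened image}. By Lemma \ref{lemma:local}, it is joined to the actual image by a linear homotopy in $G(V)$. The straightened image of a path of length $\ell r$ is a polygon with $\lesssim 1+\ell$ sides, each of length $\lesssim m_n(G(V))^{1/n}$.

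We also need three facts from differential topology; see \cite[Chapters 2, 4, 8]{Hir76}.
\begin{enumerate}[(T1)]
\item\label{t:extension} A smooth isotopy of embeddings of a compact manifold into an open set $V$ extends to a compactly supported isotopy of $V$.
\item\label{t:disk} Any two smooth embeddings of a closed $k$-ball into a domain $V\subset \R^d$, orientation-preserving if $k=d$, differ by a compactly supported isotopy of $V$.
\item\label{t:tube} Consider two embeddings of the tube $[0,1]\times \br B^{\,n-1}$ into an $n$-manifold that agree near the ends and whose cores are homotopic relative to the endpoints. Then they are isotopic relative to the ends, possibly after one of them is given a full twist about its core.
\end{enumerate}
The last fact uses $n\geq4$. It follows from general position for the cores, the uniqueness of tubular neighborhoods, and $\pi_1(SO(n-1))=\Z/2$.

\subsection{Beads}
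In $\R^{n-1}$ let $B_0=B(0,2)$, let $D$ be the closed unit ball of $\R^{n-2}\times\{0\}$, let $c=\partial D$, and let $N$ be the open $(1/4)$-neighborhood of $c$. Note that $c$ is a connected sphere of codimension two in $\R^{n-1}$.

\begin{lemma}\label{lemma:solenoid}
There exists a smooth isotopy $v_\tau$, $0\leq\tau\leq1$, compactly supported in $B_0$ and stationary near $\tau=0,1$, such that $v_0=\id$ and $g=v_1$ has the following properties: $\br N\subset g(N)$, and $g^{-1}(c)$ is homologous to $2c$ in $N$.
\end{lemma}

\begin{proof}
Translate $D$ by $\pm1/8$ in the last coordinate and join the two copies by a small band $[0,1]\times \br B^{\,n-3}$ that lies in $N$. The normal space to the core of the band has dimension $n-2$, so the band can be twisted in order to respect the orientations of both copies. We obtain a smooth disk $D'\subset B_0$ whose boundary lies in $N$ and is homologous there to $2c$. By \ref{t:disk}, a compactly supported isotopy of $B_0$ ends in a map $g_0$ with $g_0(D)=D'$. After precomposing with an isotopy that fixes $c$ and squeezes $\br N$ towards $c$, we have $g_0(\br N)\subset N$. Take $g=g_0^{-1}$.
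\end{proof}

For $t\leq2$ we set $N_t=N$ and $V_t=\id$. For $t=i+\tau$, where $i\geq2$ is an integer and $0\leq\tau<1$, we set $N_t=v_\tau(N)$ and $V_t=v_\tau\circ g^{i-2}$. Then $V_t$ depends smoothly on $t$ and
\begin{align}\label{bead:inclusion}
N_t\subset V_t(N).
\end{align}
For an integer $J\geq4$ we define the \textit{bead} $T_J$, the \textit{capped bead} $T_J^+$, and the \textit{filled bead} $X_J$ by
\begin{align*}
T_J&=(B_0\times(-3,-1))\cup\{(x,t): -3<t<J+1,\ x\in N_t\},\\
T_J^+&=T_J\cup (B_0\times(J-1,J+1)),\\
X_J&=(B_0\times(-3,-1))\cup (N\times(-3,2))\cup (B_0\times(1,J+1)).
\end{align*}
These are connected open sets with $T_J\subset T_J^+\subset X_J$. By van Kampen's theorem, $X_J$ is simply connected.

The track of $g^{-1}(c)$ under the isotopy $v_\tau$ shows that $c\times\{3\}$ is homologous to $2c\times\{2\}$ in $T_J\cap\{2\leq t\leq 3\}$. Replace $c$ and $D$ by close polyhedral approximations, and fix an affine chain $Y_2$ in $T_J\cap\{3/2<t<7/2\}$ with $\partial Y_2=c\times\{3\}-2c\times\{2\}$. Let $Y_i$ be its translate by $i-2$ in the $t$-direction. Orient $Y_0=D\times\{-2\}+c\times[-2,2]$ so that $\partial Y_0=c\times\{2\}$. Then
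\begin{align*}
Z_J=Y_0+\sum_{i=2}^{J-1}2^{1-i}\,Y_i-2^{2-J}D\times\{J\}
\end{align*}
is a real $(n-2)$-cycle in $T_J^+$. We write $Z_J=\sum w_\sigma\sigma$ and assign the \textit{height} $t(\sigma)=i$ to the simplices of $Y_i$ and the height $J$ to those of $D\times\{J\}$. The next properties hold with constants independent of $J$; for \ref{b:path} we use the periodicity of $N_t$.
\begin{enumerate}[(B1)]
\item\label{b:weight} $\sum_{t(\sigma)=i}|w_\sigma|\lesssim 2^{-i}$ for each $i$.
\item\label{b:path} There exists $r_0=r_0(n)>0$ such that each point of each simplex $\sigma$ is joined to $(0,-2)$ by a path of length $\lesssim 1+t(\sigma)$ whose $r_0$-neighborhood lies in $T_J^+$.
\item\label{b:meridian} In the slab $|t|<1$ the cycle $Z_J$ coincides with $c\times(-1,1)$. In particular, it has linking number $\pm1$ with a meridian of $N$ in $\R^{n-1}\times\{0\}$.
\end{enumerate}

\subsection{Hinges}
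A hinge depends on three parameters: a length $S\geq20$, a number $\delta=1/(10M)$ with $M\in\N$, and a number $\theta\in(0,1)$. Let $\B=B(0,4)\subset\R^{n-1}$. We define the \textit{box} and the \textit{cable} by
$$\Pi=(-55,55)\times(-5,5)^{n-2}\times(-11,1)\quad\textrm{and}\quad C_S=\B\times(-1,S).$$
The \textit{end} of the cable is $\B\times(S-6,S)$. The \textit{leaves} are
$$P=\Pi\cap\{x_1>\delta,\ s<-\delta\}\quad\textrm{and}\quad Q=\Pi\cap\{x_1<-\delta,\ s<-\delta\},$$
and they contain the points $p=(50e_1,-5)$ and $q=(-50e_1,-5)$, respectively.

\smallskip\noindent
\textbf{The beads.} Let $r$ be a smooth non-increasing function with $r(s)=1$ for $s\leq3\delta$, $r(s)=\theta$ for $s\geq4\delta$, and $|r'|\leq2/\delta$. Define $s(t)$ by $s(0)=0$ and $s'=\delta r(s)$. For each of the $2M$ points $a=a_i^\pm=\delta(\pm4e_1+10ie_2)$, $1\leq i\leq M$, we set
$$\Lambda_a(x,t)=\bigl(a+\delta r(s(t))x,\ s(t)\bigr),\quad x\in B_0.$$
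The matrix $D\Lambda_a$ is a multiple of a shear with entries of size at most $4$, so $K_{\Lambda_a}\lesssim1$. Let $J$ be the largest integer with $s(J+2)\leq S-4$. The beads of the hinge are the sets $\Lambda_a(T_J)$. Those with $a=a_i^+$ stand on $P$ and those with $a=a_i^-$ stand on $Q$. Their caps lie in the end of the cable, and the filled beads $\Lambda_a(X_J)$ are pairwise disjoint.

\smallskip\noindent
\textbf{The pin.} Let $\gamma_0$ be a smooth simple closed curve in the $(x_2,s)$-plane that consists of the segment $[0,2]e_2\times\{0\}$, the vertical segments $\{-e_2,3e_2\}\times[1,S-2]$, two corners in $0\leq s\leq1$, and an arc in $S-2\leq s\leq S-1$. The shapes of the last three pieces are fixed.

Since $n-1\geq3$, there exists a smooth embedded arc $\alpha\subset\R^{n-1}\cap B(0,10)$ from $-5e_2$ to $5e_2$ with the following properties. Its interior lies in $\{|x_2|<5\}$, it agrees with the straight segment near its endpoints, and it avoids $\br N\pm4e_1$. Moreover, in the complement of these two sets it is homotopic to the straight segment with the commutator of their two meridians inserted. We fix $\alpha$ once and for all. Let $\gamma$ be obtained from $\gamma_0$ by replacing the segment $\delta(10ie_2+[-5e_2,5e_2])\times\{0\}$ with $\delta(10ie_2+\alpha)\times\{0\}$ for each $i$. We fix $\rho=\rho(n)\in(0,1/2)$ so small that the closed $2\rho\delta$-neighborhoods of $\gamma$ and $\gamma_0$ are tubular and avoid the filled beads. Let $\mathcal N$ be the open $\rho\delta$-neighborhood of $\gamma$. The \textit{pin} is the set $\mathcal N\cap\{s<S-4\}$.

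The curve $\gamma_0$ is contractible in $C_S\cap \{x_1=0\}$. Hence, in the complement of the filled beads in $C_S$, the loop $\gamma$ represents
\begin{align}\label{hinge:word}
[\mu_1^+,\mu_1^-]\,[\mu_2^+,\mu_2^-]\cdots[\mu_M^+,\mu_M^-],
\end{align}
where $\mu_i^\pm$ is a meridian of the bead at $a_i^\pm$.

\smallskip
The \textit{hinge} $W$ is the union of the two leaves, the $2M$ beads, and the pin. We denote by $W^+$ the union of $W$ and the end of the cable. Thus $W^+$ contains the capped beads and the whole tube $\mathcal N$.

\subsection{The hinge lemma}

\begin{lemma}[Hinge lemma]\label{lemma:hinge}
For each $K\geq1$ there exist $C,\delta_0>0$, depending only on $n$ and $K$, with the following property. Suppose that $\delta\leq\delta_0$ and $S\leq\delta^{-1/n}$. If $G\colon\Pi\cup C_S\to\R^n$ is a topological embedding that is $K$-quasiconformal in $W^+$, then
$$|G(p)-G(q)|^n\leq C\,m_n(G(W^+)).$$
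\end{lemma}

It is essential that the constants do not depend on $\theta$. We will use the next form of the triple linking number. For a closed $1$-form $\omega$ and a loop $a$ we denote the period by $\omega(a)$.

\begin{lemma}\label{lemma:heisenberg}
Let $\omega,\omega',\eta$ be smooth $1$-forms in an open set $V$ with $d\omega=d\omega'=0$ and $d\eta=\omega\wedge\omega'$. Let $\Gamma$ be a piecewise smooth loop that is freely homotopic in $V$ to $\prod_k[a_k,b_k]$, and let $\Phi$ be the primitive of $\omega$ along $\Gamma$ that vanishes at the initial point. Then
$$\int_\Gamma\Phi\,\omega'-\int_\Gamma\eta=\sum_k\bigl(\omega(a_k)\omega'(b_k)-\omega(b_k)\omega'(a_k)\bigr).$$
\end{lemma}

\begin{proof}
On the universal cover $\Phi$ is a function and $\Phi\omega'-\eta$ is closed. Thus the left-hand side defines a function $\mathcal I$ on the fundamental group, and $\mathcal I(ab)=\mathcal I(a)+\mathcal I(b)+\omega(a)\omega'(b)$. This says that $(\omega,\omega',\mathcal I)$ is a homomorphism to the Heisenberg group. The commutator $[a,b]$ is mapped to the central element $(0,0,\omega(a)\omega'(b)-\omega(b)\omega'(a))$, and the claim follows.
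\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:hinge}]
We may assume that $m_n(G(W^+))=1$. Let $\widehat Z_a=\sum w_\sigma\widehat\sigma$ be the straightened image of $Z_J$ under $G\circ\Lambda_a$. The subdivision affects \ref{b:weight} only by a constant that depends on $n$ and $K$. The cycle $\widehat Z_a$ is homologous to $G(\Lambda_a(Z_J))$ in the simply connected open set $\widehat X_a=G(\Lambda_a(X_J))$. We set $j=\lceil10\log_2(1/\delta)\rceil$ and call a simplex \textit{high} if $t(\sigma)\leq j$ and \textit{low} otherwise; the names refer to the size of the coefficients. By \ref{b:weight},
\begin{align}\label{hinge:weights}
\sum_{\sigma}(1+t(\sigma))|w_\sigma|\lesssim1\quad\textrm{and}\quad\sum_{\sigma\ \mathrm{low}}(1+t(\sigma))|w_\sigma|\lesssim j2^{-j}\lesssim\delta^9.
\end{align}

\smallskip\noindent
\textbf{Most beads stay near their leaf.} Let $b_a=(a,-2\delta)=\Lambda_a(0,-2)$. For $a=a_i^+$ and $0\leq\tau\leq2$, the point $b_a+\tau(e_1,-1)$ has distance at least $\delta+\tau$ from $\partial P$. For $k\geq0$, let $U_{i,k}\subset P$ be the $2^{k-1}\delta$-neighborhood of the part of this segment where $2^k\delta\leq\delta+\tau\leq2^{k+1}\delta$. The image of that part has diameter $\lesssim m_n(G(U_{i,k}))^{1/n}$. For fixed $k$, each point lies in $\lesssim2^k$ of the sets $U_{i,k}$. The last point of the segment is joined to $p$ by a segment that stays at distance at least $1$ from $\partial P$. By H\"older's inequality,
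$$\frac1M\sum_{i=1}^M|G(b_{a_i^+})-G(p)|\lesssim1+\sum_{k:\,2^k\delta\leq3}(2^k\delta)^{1/n}\lesssim1.$$

By \ref{b:path}, each simplex $\widehat\sigma$ is joined to $G(b_a)$ by a polygon in $\widehat X_a$ with $\lesssim1+t(\sigma)$ sides. If $\sigma$ is high, then $\widehat\sigma$ and its polygon lie within distance $\lesssim j\,m_n(G(\Lambda_a(T_J^+)))^{1/n}$ of $G(b_a)$. The capped beads are disjoint, so the average of this quantity over $a$ is $\lesssim j\delta^{1/n}\lesssim1$.

The same estimates hold for $Q$. By Chebyshev's inequality, there exist $C_1=C_1(n,K)$ and a set $I$ of at least $M/2$ indices such that for $i\in I$ the high simplices of $\widehat Z_{a_i^+}$ and their polygons lie in $B(G(p),C_1)$, and those of $\widehat Z_{a_i^-}$ lie in $B(G(q),C_1)$.

Suppose, for the sake of contradiction, that $|G(p)-G(q)|>2C_1+4$. After a rigid motion of the target, whose coordinates we denote by $y$, the first ball lies in $\{y_1<-2\}$ and the second in $\{y_1>2\}$.

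\smallskip\noindent
\textbf{Dual forms.} Fix $\varepsilon\in(0,1)$ so small that the closed $\varepsilon$-neighborhood of the support of each $\widehat Z_a$ lies in $\widehat X_a$. Let $\varphi\geq0$ be a smooth function with integral $1$, supported in $B(0,\varepsilon)$. For an oriented convex polyhedron $A$ of codimension $k$, with unit normal $k$-covector $\nu_A$, we set
$$[A](y)=\Bigl(\int_A\varphi(y-z)\,dz\Bigr)\nu_A,$$
and we set $[A]=0$ if $A$ is degenerate. Then $d[A]=\pm[\partial A]$, with a sign that depends only on the dimensions. The form $[A]$ is the product of a function with values in $[0,1]$ and the pull-back of a probability density on $\R^k$ under an affine map. Hence, by a change of variables, for every segment $\ell$ and every triangle $\Delta$ we have
\begin{align}\label{hinge:crofton}
\int_\ell|[A]|\leq1,\quad\int_\Delta|[A]\wedge[A']|\leq1,\quad\textrm{and}\quad\int_\Delta|[A'']|\leq1,
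\end{align}
whenever $A,A'$ have codimension one and $A''$ has codimension two.

For $a=a_i^\pm$ we define
$$\Omega_a=\sum w_\sigma[\widehat\sigma]\quad\textrm{and}\quad\omega_a=\sum w_\sigma\bigl[\widehat\sigma\mp[0,\infty)e_1\bigr].$$
Since $\widehat Z_a$ is a cycle, the half-cylinders can be oriented so that $d\omega_a=\Omega_a$. Let $\omega_a^\hi$ be the part of $\omega_a$ that comes from the high simplices. For $i\in I$ we have
\begin{align}\label{hinge:supports}
\supp\omega_{a_i^+}^\hi\subset\{y_1<-1\}\quad\textrm{and}\quad\supp\omega_{a_i^-}^\hi\subset\{y_1>1\}.
\end{align}

\smallskip\noindent
\textbf{Triple linking numbers.} Let $\Gamma\subset G(\mathcal N)$ be the straightened image of $\gamma$. It is a closed polygon with $L\lesssim S/\delta\leq\delta^{-1-1/n}$ sides. We take the division points of $\gamma$ equally spaced, so that the balls of radius $\rho\delta$ around them have bounded overlap. Lemma \ref{lemma:local} and H\"older's inequality then give
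\begin{align}\label{hinge:length}
\operatorname{length}(\Gamma)\lesssim L^{1-1/n}\lesssim\delta^{-1+1/n^2}.
\end{align}

Fix $i,l\in I$. We write $\omega,\Omega,\widehat X$ for the objects associated with $a_i^+$, and $\omega',\Omega',\widehat X'$ for those associated with $a_l^-$. The sets $\widehat X,\widehat X'$ are disjoint and simply connected. Thus $\omega'=du'$ in $\widehat X$ and $\omega=du$ in $\widehat X'$, where we normalize by $u'(G(b_{a_i^+}))=u(G(b_{a_l^-}))=0$. The smooth $2$-form
$$\beta=\omega\wedge\omega'-u'\Omega+u\Omega'$$
is closed in $\R^n$, so $\beta=d\eta$ for some $\eta$. We apply Lemma \ref{lemma:heisenberg} in the complement of $\supp\Omega\cup\supp\Omega'$. There $\Gamma$ is homotopic to the image under $G$ of the word \eqref{hinge:word}. The periods of $\omega$ and $\omega'$ are linking numbers, up to sign, and an embedding of the convex set $C_S$ preserves linking numbers. By \ref{b:meridian} we obtain
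\begin{align}\label{hinge:identity}
\int_\Gamma\Phi\,\omega'-\int_\Gamma\eta=\begin{cases}\pm1,& i=l,\\ 0,& i\neq l.\end{cases}
\end{align}

We claim that $\int_\Delta|\beta|\lesssim\delta^9$ for every triangle $\Delta$. For the term $\omega\wedge\omega'$ this follows from \eqref{hinge:weights} and \eqref{hinge:crofton}, because $\omega^\hi\wedge\omega'^{\,\hi}=0$. To estimate $u'$ on the support of $[\widehat\sigma]$, integrate $\omega'$ along the polygon of $\widehat\sigma$ and along one more segment in the $\varepsilon$-neighborhood of $\widehat\sigma$. This gives $|u'|\lesssim1+t(\sigma)$. If $\sigma$ is high, then the path lies in $\{y_1<-1\}$, where $\omega'^{\,\hi}$ vanishes, so $|u'|\lesssim(1+t(\sigma))\delta^9$. By \eqref{hinge:weights} and \eqref{hinge:crofton}, we conclude that $\int_\Delta|u'\Omega|\lesssim\delta^9$. The term $u\Omega'$ is treated in the same way, and the claim is proved. Since $\Gamma$ bounds a sum of $L$ triangles, Stokes' theorem yields $|\int_\Gamma\eta|\lesssim L\delta^9$.

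Let $\Phi_i$ be the primitive of $\omega_{a_i^+}^\hi$ along $\Gamma$ that vanishes at the initial point, and set
$$A_{il}=\int_\Gamma\Phi_i\,\omega_{a_l^-}^\hi,\quad i,l\in I.$$
By \eqref{hinge:weights} and \eqref{hinge:crofton}, we have $|\int_\Gamma\Phi\,\omega'-A_{il}|\lesssim L^2\delta^9\lesssim\delta^5$. Therefore, by \eqref{hinge:identity}, the entries of the matrix $(A_{il})$ differ by $\lesssim\delta^5$ from those of a diagonal matrix with diagonal entries $\pm1$. The size of the matrix is at most $1/\delta$. If $\delta_0$ is small, it is invertible, and its rank is at least $M/2=1/(20\delta)$.

\smallskip\noindent
\textbf{Rank argument.} Cut $\Gamma$ into at most $1+\operatorname{length}(\Gamma)$ arcs of length at most $1$. Each arc misses $\{y_1<-1\}$ or $\{y_1>1\}$. We now use \eqref{hinge:supports}. In the first case all functions $\Phi_i$ are constant on the arc, so the arc contributes to $(A_{il})$ a matrix of rank at most one. In the second case it contributes nothing. By \eqref{hinge:length}, the rank of $(A_{il})$ is $\lesssim\delta^{-1+1/n^2}$. This is a contradiction if $\delta_0$ is small. Hence $|G(p)-G(q)|\leq2C_1+4$.
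\end{proof}

\subsection{Opening a hinge}
Fix a diffeomorphism $b$ of $\R$ with $0<b'\leq1$, $b(s)=s+3$ for $s\leq1$, and $b(s)=s$ for $s\geq5$. Let $\gamma_1$ be the image of the arc $\gamma_0\cap\{s\leq S-4\}$ under $(x,s)\mapsto(x,b(s))$. This arc depends only on $S$ and lies in $\{x_1=0,\ s\geq3\}$. Let $\mathcal N_1$ be its closed $(\delta/2)$-neighborhood.

\begin{lemma}\label{lemma:opening}
For every hinge there exists a compactly supported diffeomorphism $h$ of $C_S$ such that
\begin{enumerate}[\upshape(i)]
\item $h$ moves each point by at most $12$,
\item $h$ is the identity on the leaves and on the beads, and
\item $h$ maps the pin into $\mathcal N_1$, and on the pin $K_h\leq C(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a diffeomorphism from the closed $\rho$-neighborhood of $\alpha$ in $\R^n$ onto that of the straight segment, equal to the identity near the ends. Apply a scaled copy of it to each of the $M$ copies of $\alpha$, and then apply $(x,s)\mapsto(x,b(s))$. We obtain an embedding $\psi$ of the closure of the pin into $\mathcal N_1$ that is the identity for $s\geq5$ and satisfies $K_\psi\lesssim1$. These properties persist if we insert a full twist about the core along a piece of length $\delta$ in $\{s<5\}$.

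\smallskip\noindent
\textbf{Straight beads.} Let $Y=\B\setminus\bigcup_a(a+\delta\br N)$. The arc $\gamma\cap\{s\leq7\}$ projects to a path in $Y$ from $-e_2$ to $3e_2$. Choose a loop $\ell$ in $Y\setminus \br B(-e_2,\delta)$, based at $3e_2$, such that this path followed by $\ell$ is homotopic in $Y$ to the straight segment. Shrink the ball $\br B(3e_2,\delta/2)$, translate it along $\ell$, and expand it again. By \ref{t:extension} we obtain an isotopy $\phi_\tau$, $0\leq \tau\leq 1$, compactly supported in $Y\setminus \br B(-e_2,\delta)$, such that $\phi_0=\id$, the point $\phi_\tau(3e_2)$ traverses $\ell$, and $\phi_1=\id$ on $B(3e_2,\delta/2)$. Let $\chi\colon \R\to[0,1]$ be smooth, equal to $1$ on $[6,S-4]$, and equal to $0$ outside $(5,S-3)$. We set
$$h_1(x,s)=(\phi_{\chi(s)}(x),s).$$
The maps $h_1$ and $\psi$ embed the tube $\br{\mathcal N}\cap\{s\leq7\}$ into $Y\times(-\delta,7]$, and both are the identity on $\br{\mathcal N}\cap\{6\leq s\leq S-4\}$. By the choice of $\ell$, the images of the core are homotopic relative to the endpoints. By \ref{t:tube} and \ref{t:extension}, after twisting $\psi$ if necessary, there exists a diffeomorphism $h_2$, compactly supported in $Y\times(-\delta,7)$, such that $\widetilde h=h_2\circ h_1$ agrees with $\psi$ on the pin. The map $\widetilde h$ is the identity for $s\leq-\delta$ and on each set $(a+\delta N)\times\R$. It preserves the coordinate $s$ when $s\geq7$.

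\smallskip\noindent
\textbf{The actual beads.} For $s=s(t)$ define
$$\mathcal V(a+\delta x,s)=(a+\delta r(s)V_t(x),s),\quad x\in B_0.$$
Since $V_t$ is the identity near $\partial B_0$, this extends to a diffeomorphism of $C_S$ that preserves $s$ and is the identity outside $\bigcup_aB(a,3\delta)\times(2\delta,S)$. In particular, it is the identity on the leaves, on the pin, and on $\mathcal N_1$. By \eqref{bead:inclusion}, the part of $\Lambda_a(T_J)$ in $\{s\geq-\delta\}$ lies in $\mathcal V((a+\delta N)\times(-1,S))$. Therefore $h=\mathcal V\circ\widetilde h\circ\mathcal V^{-1}$ satisfies (ii) and (iii). It preserves $\B\times(-1,7)$ and each slice $\B\times\{s\}$ with $s\geq7$, which gives (i).
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}\label{section:proof}

\subsection{Preliminaries}
We need two ways of reducing the distortion of a diffeomorphism $F$ of $\R^n$ on a prescribed set.

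\begin{lemma}\label{lemma:star}
Let $R$ be a compact set that is star-shaped with respect to a point $v$, and let $V$ be a neighborhood of $R$. There exists a diffeomorphism $H$, compactly supported in $V$, such that $F\circ H$ is a similarity near $R$.
\end{lemma}

\begin{proof}
By \ref{t:disk}, there exists $H'$, compactly supported in a small ball around $v$, such that $F\circ H'$ is a similarity in a smaller ball $B$ around $v$. Cut off the vector field $z\mapsto v-z$ outside a neighborhood of $R$. Its flow for a long time is a diffeomorphism $H''$ that is a homothety near $R$ and maps $R$ into $B$. Take $H=H'\circ H''$.
\end{proof}

\begin{lemma}\label{lemma:arc}
Let $\kappa>1$, let $\beta$ be a smooth compact arc, and let $A$ be a closed set such that $A\cap\beta$ is either empty or a subarc on which $K_F<\kappa$. For each $\varepsilon>0$ there exists a diffeomorphism $H$ that moves points by less than $\varepsilon$, is compactly supported in the $\varepsilon$-neighborhood of $\beta$ minus $A$, and satisfies $K_{F\circ H}<\kappa$ on $\beta$.
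\end{lemma}

\begin{proof}
Parametrize $\beta$ by arclength $u$ and write $F_u=DF(\beta(u))$. We first find a smooth family of matrices $L_u$ with positive determinant and distortion less than $\kappa$, such that $L_u\beta'(u)=F_u\beta'(u)$, and $L_u=F_u$ near $A\cap\beta$. If $A\cap\beta=\emptyset$, we take $L_u$ conformal. Otherwise let $u_0$ lie slightly beyond an endpoint of $A\cap\beta$, and continue past $u_0$ by $L_u=C_uF_{u_0}R_u$. Here $R_u$ is a rotation taking $\beta'(u)$ to $\beta'(u_0)$, $C_u$ is a conformal matrix taking $F_{u_0}\beta'(u_0)$ to $F_u\beta'(u)$, and $R_{u_0}=C_{u_0}=\id$. The distortion of $L_u$ equals that of $F_{u_0}$. We smooth the junction by a convex combination near $u_0$.

The matrices $\Xi_u=F_u^{-1}L_u$ fix $\beta'(u)$, have positive determinant, and equal the identity near $A\cap\beta$. Since the parameter ranges over an interval, there is a smooth homotopy $\Xi_{u,\tau}$ from $\id$ to $\Xi_u$ through families with these three properties. For $z\perp\beta'(u)$, consider at the point $\beta(u)+z$ the vector
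$$\chi(|z|/\varepsilon')\,(\partial_\tau\Xi_{u,\tau})\,\Xi_{u,\tau}^{-1}z,$$
where $\chi$ is a cutoff function equal to $1$ near $0$. We also cut off along a short extension of $\beta$ beyond its endpoints. This time-dependent vector field vanishes on $\beta$ and has size $O(\varepsilon')$. Its time-one map $H$ fixes $\beta$ pointwise and satisfies $DH(\beta(u))=\Xi_u$. For small $\varepsilon'$ it has the required properties.
\end{proof}

For $d>0$ consider the lattice $100d\,\Z^n$ and its edges. The \textit{cell} of a vertex is the closed cube of side $100d$ centered at it. For each edge $e$ we fix a similarity $\Theta_e$ of ratio $d$ that takes $p,q$ to the endpoints of $e$ and takes coordinate directions to coordinate directions. We set $\Pi_e=\Theta_e(\Pi)$ and $\Sigma=\bigcup_e\br{\Pi}_e$. The box $\br \Pi_e$ lies in the interior of the union of the cells of the endpoints of $e$. Two boxes meet only near a common vertex.

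\subsection{Installing hinges}
The next proposition is the inductive step of the construction.

\begin{prop}\label{prop:step}
There exists $K_0=K_0(n)$ with the following property. Let $O$ be a bounded domain, let $U$ be an open set that meets $O$, let $F$ be a diffeomorphism of $\R^n$ with $K_F<K_0$ outside $O$, and let $\varepsilon>0$. Then there exist a domain $O'$ with $\br{O'}\subset O$, a diffeomorphism $H$ that is compactly supported in $O$ and moves points by less than $\varepsilon$, and a number $d\in(0,\varepsilon)$, such that the following statements hold.
\begin{enumerate}[\upshape(i)]
\item $K_{F\circ H}<K_0$ outside $O'$.
\item Each edge $e$ of $100d\,\Z^n$ is of one of two types. If $e$ is \emph{plain}, we set $W_e=W_e^+=\Pi_e$. If $e$ is \emph{hinged}, then $\Theta_e|_\Pi$ extends to a smooth embedding $\Theta_e\colon\Pi\cup C_S\to O$, with distortion at most $K_0$, that maps the end of the cable into $U$. In this case we set $W_e=\Theta_e(W)$ and $W_e^+=\Theta_e(W^+)$, where $W$ is a hinge with $\delta<\varepsilon$ and $S\leq\delta^{-1/n}$.
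\item The sets $W_e$ are disjoint from $O'$, and each point lies in at most $2n$ of the sets $W_e^+$.
\end{enumerate}
\end{prop}

\begin{proof}
The constant $K_0$ is specified in the course of the proof. We choose the parameters in the order $d$, $S$, $\delta$, $\theta$.

\smallskip\noindent
\textbf{Choice of the lattice and the cables.} Let $X\subset O$ be a continuum that contains the compact set $\{K_F\geq K_0\}$ and a ball in $U$. A vertex is \textit{free} if its cell meets $X$, and \textit{fixed} otherwise. Thus, $K_F<K_0$ on the cells of fixed vertices. An edge is hinged if it has a free endpoint, and plain otherwise. Let $O_*$ be the interior of the union of the cells of all endpoints of hinged edges. This is a domain that contains $X$. We take $d$ so small that $\br{O_*}\subset O$ and that a whole free cell lies in $U$.

For each hinged edge $e$ attach to $\Sigma$ the chimney $\Theta_e(\br\B\times[1,3])$. The complement in $O_*$ of $\Sigma$ and the chimneys is connected. In it we choose pairwise disjoint smooth arcs, one for each hinged edge, that start vertically at $\Theta_e(0,3)$ and end in $U$. We now redefine $\Theta_e$ on the part of the cable where $s\geq2$. Inside the chimney we taper the cable down to a small relative width $\theta_0$, by a map of the same form as $\Lambda_a$. Then we continue along the arc by
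$$(x,s)\mapsto\beta(u)+d\theta_0R_ux,\qquad du/ds=d\theta_0,$$
where $\beta$ is the arclength parametrization and $R_u$ is a smooth orthonormal normal frame. We stop at the value $S=S_e$ that corresponds to the endpoint of the arc. If $\theta_0$ is small, then $S\geq 20$ and $\Theta_e$ is an embedding with $K_{\Theta_e}\lesssim1$ and $\|D\Theta_e\|\lesssim d$ that maps the end of the cable into $U$. Moreover, the sets $\Theta_e(C_S)$ are pairwise disjoint subsets of $O_*$, and they avoid $\Sigma$ where $s>1$. This gives the bound for the overlap in (iii).

\smallskip\noindent
\textbf{Three corrections.} Each of the next three diffeomorphisms is compactly supported in $O_*$ and moves points by $\lesssim d$.

First, apply Lemma \ref{lemma:arc} to the arcs $\Theta_e(\gamma_1)$, with $A=\Sigma$ and $\kappa=2$. We obtain $H_1$ such that $F_1=F\circ H_1$ equals $F$ near $\Sigma$ and has distortion less than $2$ on these arcs. Choose $\delta<\varepsilon$ so small that $S_e\leq\delta^{-1/n}$ and $K_{F_1}<2$ on $\Theta_e(\mathcal N_1)$ for all hinged edges $e$.

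Second, consider the two convex sets
$$\br\Pi\cap\{x_1\geq\delta,\ s\leq5\delta\}\quad\textrm{and}\quad\br\Pi\cap\{x_1\leq-\delta,\ s\leq5\delta\}.$$
For a vertex $v$, let $R_v$ be the union of those images of these sets, under the maps $\Theta_e$ with $e$ hinged, that contain $v$. If it is non-empty, $R_v$ is star-shaped with respect to $v$ and lies in $\Sigma$ and in the interior of the cell of $v$. For each free vertex $v$ apply Lemma \ref{lemma:star} to $R_v$, where $V$ is the interior of the cell minus the sets $\Theta_e(\mathcal N_1)$. We obtain $H_2$ and $F_2=F_1\circ H_2$. Let $A$ be the union of all sets $R_v$, all closed plain boxes, and all sets $\Theta_e(\mathcal N_1)$. On the sets $R_v$ with $v$ free the map $F_2$ is a similarity. On the other sets $R_v$ and on the plain boxes it agrees with $F$. Hence $K_{F_2}<K_0$ on $A$, and we still have $K_{F_2}<2$ on $\Theta_e(\mathcal N_1)$.

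Third, consider the axes $\Theta_e(\{a\}\times[4\delta,S-4])$ of the beads. They are pairwise disjoint, and each of them meets $A$ in its initial subarc $4\delta\leq s\leq5\delta$. Lemma \ref{lemma:arc}, with $\kappa=K_0$, gives $H_3$ such that $F_3=F_2\circ H_3$ equals $F_2$ near $A$ and has distortion less than $K_0$ on the axes. The closure of a bead lies in the union of a set $R_v$ and the image of the closed $2\delta\theta$-neighborhood of $\{a\}\times[4\delta,S-4]$. We choose $\theta$ so small that $K_{F_3}<K_0$ on the closures of all beads. The hinges are now determined.

\smallskip\noindent
\textbf{Opening the hinges.} Let $H_4=\Theta_e\circ h\circ\Theta_e^{-1}$ on each cable, where $h$ is given by Lemma \ref{lemma:opening}, and let $H_4$ be the identity elsewhere. We set $H=H_1\circ H_2\circ H_3\circ H_4$. This map is compactly supported in $O_*$ and moves points by $\lesssim d$, hence by less than $\varepsilon$ if $d$ was chosen small enough. On the plain boxes, the leaves, and the beads $H_4$ is the identity, so $K_{F\circ H}<K_0$ on their closures. The pins are mapped by $H_4$, with distortion $\lesssim1$, into the sets where $K_{F_3}<2$. Thus, on the pins $K_{F\circ H}$ is bounded by a constant that depends only on $n$, and not on $K_0$. We take $K_0$ larger than this constant, larger than $2$, and larger than the bound for $K_{\Theta_e}$. Then $K_{F\circ H}<K_0$ on the closed set $Y=\bigcup_e\br{W_e}$. The same inequality holds outside $O_*$.

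\smallskip\noindent
\textbf{Choice of $O'$.} We claim that $O_*\setminus Y$ is connected. We use the following elementary fact. If $Y'$ is relatively closed in a domain $O''$, and $Y'\subset V\subset O''$ for an open set $V$ such that $V\setminus Y'$ is non-empty and connected, then $O''\setminus Y'$ is connected. Indeed, a path can be rerouted inside $V\setminus Y'$ between a point just before its first visit to $Y'$ and a point just after its last visit.

Removing from $O_*$ the closures of the plain boxes and of the leaves gives a connected set. Next we remove the closures of the beads, one at a time, using $V=\Theta_e(\Lambda_a(B_0\times(-1,J+2)))$. Each slice $B_0\times\{t\}$ meets $\br{T_J}$ in the empty set or in the image of $\br N$ under a compactly supported diffeomorphism of $B_0$. The complement of this set in the slice is connected, since $c$ has codimension two, and it contains a fixed neighborhood of $\partial B_0$. So the fact applies. Finally, the closure of each pin is a tube around an arc, disjoint from the sets that have been removed, and we take $V$ to be a slightly larger tube. This proves the claim.

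The set $\{K_{F\circ H}\geq K_0\}$ is a compact subset of the domain $O_*\setminus Y$. Let $O'$ be a domain that contains it and whose closure lies in $O_*\setminus Y$. Then (i)--(iii) hold.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $O_0$ be the unit ball, and let $F_0$ be a diffeomorphism, compactly supported in $O_0$, with $K_{F_0}>K_0$ at some point. A homeomorphism that is a uniform limit of $K_0$-quasiconformal maps is $K_0$-quasiconformal \cite[Theorem 37.2]{Vai71}. Hence there exists $\varepsilon_0>0$ such that no $K_0$-quasiconformal homeomorphism of $\R^n$ lies within distance $\varepsilon_0$ of $F_0$ in the supremum norm.

Let $U_0,U_1,\dots$ be a sequence in which each ball with rational center and radius occurs infinitely often. Given $O_k$ and $F_k$, we apply Proposition \ref{prop:step} with $U=U_k$ if this ball meets $O_k$, and with $U=O_k$ otherwise. We obtain $O_{k+1}=O'$, $F_{k+1}=F_k\circ H$, and a number $d_k$. We take $\varepsilon\leq2^{-k}$ so small that $|F_{k+1}-F_k|\leq2^{-k-1}\varepsilon_0$ everywhere. We also have $|F_{k+1}^{-1}-F_k^{-1}|\leq2^{-k}$. Therefore $F_k$ converges uniformly to a homeomorphism $F_\infty$ of $\R^n$ with $|F_\infty-F_0|\leq\varepsilon_0$. The set
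$$E=\bigcap_kO_k=\bigcap_k\br{O_k}$$
is a continuum. The sets $W_e$ of every stage avoid $E$, and at stage $k$ they cover the balls of radius $4d_k$ around all vertices of $100d_k\Z^n$. Thus $E$ has no Lebesgue density points, and $m_n(E)=0$.

\smallskip\noindent
\textbf{Non-removability.} Outside $O_k$ we have $F_\infty=F_k$. So $F_\infty$ is smooth and $K_0$-quasiconformal in $\R^n\setminus E$. If it were quasiconformal in $\R^n$, then it would be $K_0$-quasiconformal, because $m_n(E)=0$. This contradicts the choice of $\varepsilon_0$ and proves (i).

\smallskip\noindent
\textbf{Unique continuation.} Let $f$ be as in (ii). There exist a rational ball $U\subset\Omega$ that meets $E$ and $K'\geq K$ such that $f$ is $K'$-quasiconformal in $(\Omega\setminus E)\cup U$. Fix open sets with $E\subset\Omega'\subset\subset\Omega''\subset\subset\Omega$. We consider only large indices $k$ with $U_k=U$. Let $\mathcal E_k$ be the set of edges of the cubes of $100d_k\Z^n$ that meet $\Omega'$. For $e\in\mathcal E_k$ we have $W_e^+\subset\Omega''$, since $O_k\subset\Omega'$ for large $k$, and $f$ is $K'$-quasiconformal in $W_e^+$. If $v,w$ are the endpoints of $e$, then
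\begin{align*}
|f(v)-f(w)|^n\leq C(n,K')\,m_n(f(W_e^+)).
\end{align*}
For a plain edge this follows from Lemma \ref{lemma:local}. For a hinged edge it is Lemma \ref{lemma:hinge}, applied to $G=f\circ\Theta_e$; the lemma applies for large $k$ because $\delta<2^{-k}$.

Let $f_k$ be the map that agrees with $f$ at the vertices and is multilinear on each of these cubes. By the bounded overlap of the sets $W_e^+$,
$$\int_{\Omega'}\|Df_k\|^n\leq C(n)\sum_{[v,w]\in\mathcal E_k}|f(v)-f(w)|^n\leq C(n,K')\,m_n(f(\Omega''))<\infty.$$
Since $f_k\to f$ uniformly in $\Omega'$, we conclude that $f\in W^{1,n}(\Omega')$, and hence $f\in W^{1,n}_{\loc}(\Omega)$. The inequality $\|Df\|^n\leq KJ_f$ holds almost everywhere, because $m_n(E)=0$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:minimal}]
Let $E$ be as in Theorem \ref{theorem:main}. It is not removable, so it is not a point. Let $A\subsetneq E$ be compact. A homeomorphism that is quasiconformal outside $A$ is quasiconformal outside $E$ and near each point of $E\setminus A$. Therefore it is quasiconformal, and $A$ is removable. This also gives (iii), since $E$ is connected. For (i), take a hyperplane that separates two points of $E$ and intersect $E$ with the two closed half-spaces. For (ii), let $\Omega$ be a ball centered on $E$ such that $A=E\cap\br\Omega\neq E$. The map $F_\infty$ is quasiconformal in $\Omega\setminus A$. It is not quasiconformal in $\Omega$, since otherwise it would be quasiconformal in $\R^n$ by unique continuation.
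\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:patterns}]
For each subset $I\notin\Delta$ of $\{1,\dots,m\}$ take a similar copy $E^I$ of $E$ inside an open ball $\Omega^I$, with these balls pairwise disjoint. Choose pairwise disjoint open balls $U_i^I\subset\Omega^I$, $i\in I$, that meet $E^I$. We set
$$A_i=\bigcup_{I\notin\Delta,\ i\in I}\Bigl(E^I\setminus\bigcup_{l\in I\setminus\{i\}}U_l^I\Bigr).$$
If $I\notin\Delta$, then $\bigcup_{i\in I}A_i$ contains $E^I$ and is not removable. Suppose that $I\in\Delta$ and that $f$ is a homeomorphism of $\R^n$ that is $K$-quasiconformal outside $\bigcup_{i\in I}A_i$. For each $I'\notin\Delta$ there exists $l\in I'\setminus I$, and $f$ is quasiconformal in $U_l^{I'}$. By Theorem \ref{theorem:main} (ii), $f$ is $K$-quasiconformal in $\Omega^{I'}$. Hence $f$ is $K$-quasiconformal in $\R^n$.
\end{proof}

\end{document}
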